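\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}

\title{\Large Highly Accurate Optimal Transport with an Almost-Linear Number of Nearest-Neighbor Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two discrete distributions supported on $n$ points and a ground cost bounded by $\Delta$, the optimal transport (OT) problem asks for the cheapest way to move one distribution onto the other. We show that, for every ground cost, solving it to high accuracy is almost as easy as dynamic nearest-neighbor searching.
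\begin{enumerate}
\item[(i)] \emph{Arbitrary ground costs:} We give a Las Vegas algorithm that computes a transport plan within an additive error $\eps$ of optimal in $n^{1+o(1)}\Phi(n)\log^2(2\Delta/\eps)$ expected time, where $\Phi(n)$ is the time per operation of a dynamic weighted nearest-neighbor structure. For integer costs and masses it computes an exact optimum. Earlier algorithms need about $n^{3/2}$ such operations for matching and $n^2$ for general masses.
\item[(ii)] \emph{Geometric ground costs:} For the Euclidean and squared-Euclidean costs, the running time is subquadratic in every fixed dimension. It is almost linear in the plane and roughly $n^{4/3}$ in $\R^3$.
\item[(iii)] \emph{Maximum and bottleneck matching:} A maximum matching in a bipartite disk graph, and a Euclidean bottleneck matching of planar points with polynomially bounded integer coordinates, can be computed in $n^{1+o(1)}$ expected time. The previous bound was roughly $n^{4/3}$, even for congruent disks.
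\end{enumerate}
\end{abstract}

\section{Introduction}

Optimal transport measures how far apart two distributions are by the least cost of reshaping one into the other. It is a standard tool in statistics, machine learning and geometry~\cite{PC}, and it contains bipartite matching as a special case. In geometric instances the costs are given implicitly, so one hopes to solve the problem without looking at most of them. Near-linear running times are known at low accuracy, but the known bounds at high accuracy are polynomially larger. In this paper, we show that high accuracy costs little more than $n$ nearest-neighbor operations.

Let $A$ and $B$ be disjoint finite sets, $V=A\cup B$, and $n=|V|$. Let $\mu:A\to\R_{\ge0}$ and $\nu:B\to\R_{\ge0}$ have the same total mass, and let $c:A\times B\to[0,\Delta]$ be a ground cost that can be evaluated in constant time. We set $c(b,a)=c(a,b)$. A \emph{transport plan} is a function $\tau:A\times B\to\R_{\ge0}$ with marginals $\mu$ and $\nu$, represented by its nonzero entries. Its cost is $c(\tau)=\sum_{a,b}\tau(a,b)c(a,b)$, and $\OPT$ is the minimum cost of a plan. A plan is \emph{$\eps$-close} if $c(\tau)\le\OPT+\eps$.

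A \emph{dynamic weighted nearest-neighbor} (DWNN) structure stores an initially empty set of points, all from $A$ or all from $B$, each with a real weight $w(u)$. It supports insertions, deletions, and the following query: given a point $v$ of the other side and a number $\theta$, return some stored $u$ with $c(u,v)-w(u)\le\theta$, or report that there is none. Finding the weighted nearest neighbor of $v$ answers such a query. Let $\Phi(n)\ge1$ be the amortized time per operation. We work in the real RAM model. The notation $\tO$ hides factors polylogarithmic in $n$, and $O^*$ hides an arbitrarily small fixed power of $n$.

\subsubsection*{Related work.}
When the cost is a norm in fixed dimension, a $(1+\eps)$-approximate plan can be computed in time near-linear in $n$ and polynomial in $1/\eps$~\cite{KNP,FL,ARSY}. Agarwal, Raghvendra, Shirzadian and Yao~\cite{ARSY}, whose paper is our starting point, obtain $n\eps^{-O(d)}\log n\,(\log\log n)^{O(d)}$ time for polynomial spread. They also obtain a logarithmic dependence on $1/\eps$, in the semi-discrete setting, at the price of $n^{O(d)}$ time. In the discrete setting, almost-linear time minimum-cost flow~\cite{CKL,BCK23} gives high accuracy in $n^{2+o(1)}$ time for every cost.

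Since Vaidya~\cite{Vai}, the main way to use geometry at high accuracy has been to run a graph algorithm on top of a DWNN structure. The Hungarian algorithm needs $\tO(n^2)$ operations~\cite{Vai,AES,KMRSS}, and so does transportation with general masses~\cite{AFPVX}. For unit masses, about $n^{3/2}$ operations suffice for maximum matching~\cite{EIK} and for an $\eps$-close minimum-cost matching~\cite{SA}. To our knowledge these exponents have not been improved; see~\cite{RSS} for a recent account, which singles out the number of DWNN queries as a major open problem. Blikstad et al.~\cite{BBEMN} showed by a cutting-plane method that $\tO(n)$ demand queries determine a maximum matching. However, all weights may change between two of their queries, so this does not give a fast algorithm.

A second approach covers the graph by bicliques and calls a flow solver. In this way Cabello, Cheng, Cheong and Knauer~\cite{CCCK} obtain $O^*(n^{4/3})$ time for matching points to congruent disks and for planar Euclidean bottleneck matching, and $O^*(n^{3/2})$ time for matching points to arbitrary disks. These exponents come from the sizes of the covers.

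\subsubsection*{Our contributions.}
Our main result brings the number of DWNN operations, and all other work, down to almost linear.

\begin{theorem}\label{thm:main}
Let $0<\eps\le\Delta$. If $\mu$ and $\nu$ are integer-valued with total mass $U$, a Las Vegas algorithm computes an integral $\eps$-close plan in $n^{1+o(1)}\Phi(n)\log(2U)\log(2U\Delta/\eps)$ expected time. For integer costs and $\eps<1$, this plan is optimal. If $\mu$ and $\nu$ are probability distributions, an $\eps$-close plan can be computed in $n^{1+o(1)}\Phi(n)\log^2(2\Delta/\eps)$ expected time.
\end{theorem}

The theorem makes no geometric or metric assumption on $c$. Known data structures give the following two consequences.

\begin{theorem}\label{thm:geo}
Let $A,B\subset\R^d$ for a constant $d$. The factor $n^{1+o(1)}\Phi(n)$ in Theorem~\ref{thm:main} can be taken to be
\begin{enumerate}
\item[(a)] $n^{1+o(1)}$ for the Euclidean and squared-Euclidean costs if $d=2$;
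\item[(b)] $O^*(n^{2-2/(\lceil d/2\rceil+1)})$ for the squared-Euclidean cost if $d\ge3$;
\item[(c)] $O^*(n^{2-2/(\lfloor d/2\rfloor+2)})$ for the Euclidean cost if $d\ge3$.
\end{enumerate}
\end{theorem}

The exponent in (b) is that of the classical algorithm for finding a single bichromatic closest pair~\cite{AESW}. In $\R^3$ both exponents are $4/3$, whereas the earlier methods above give $11/6$ for unit masses and $2$ in general.

\begin{theorem}\label{thm:match}
Let $G$ be a bipartite graph on $n$ vertices whose adjacency can be tested in constant time. Suppose a subset of either side can be maintained under insertions, deletions, and queries for a stored neighbor of a given vertex, in amortized time $\Phi(n)$. Then a maximum matching of $G$ can be computed in $n^{1+o(1)}\Phi(n)$ expected time. In particular:
\begin{enumerate}
\item[(a)] a maximum matching in the bipartite intersection graph of two sets of disks in the plane can be computed in $n^{1+o(1)}$ expected time;
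\item[(b)] for $A,B\subset\{1,\dots,R\}^2$ of equal size, a perfect matching that minimizes the Euclidean length of its longest edge can be computed in $n^{1+o(1)}\log(2R)$ expected time.
\end{enumerate}
\end{theorem}

Our bounds are weakly polynomial. For irrational costs we obtain $\eps$-close plans rather than exact optima. For bottleneck matching with real coordinates, the almost-linear bound applies to the decision problem.

The algorithm improves the dual weights by many small steps, each of which shifts a large, implicitly represented set of points. It must keep all $|A||B|$ dual constraints satisfied, although it can afford to inspect an average point only $n^{o(1)}$ times. Three ideas make this possible.

First, an $n^{-o(1)}$ fraction of the duality gap can be closed along a trajectory on which slacks are nearly \emph{monotone}. We may \emph{pin} a pair at any time, and afterwards it never loses more than a tiny fraction of its slack. Second, for each scale of slack we cover the points by clusters that only split, and we measure dual weights relative to their cluster. Heavily pinned paths hold a cluster together, so these relative weights rarely change. Third, because they rarely change, the future of a cluster has a short description. A union bound over all possible futures then shows that pinning $n^{1+o(1)}$ random pairs makes \emph{every} slack nearly monotone.

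Several tools come from earlier work. Dual steps along approximate minimum-ratio cuts, and the data structure that finds them, are due to van den Brand et al.~\cite{BCK24}, building on~\cite{Kar,CKL}; see~\cite{Li} for another use of that structure. Our clusters use ball growing as in~\cite{AP}, the cut-matching game~\cite{KRV}, expander pruning~\cite{SW} and Even--Shiloach levels~\cite{ES}, in the spirit of the robust cores of~\cite{BGS}. Sampling endangered constraints follows Clarkson~\cite{Cla} and the theory of $\eps$-nets~\cite{HW}. Our sampler uses random hash functions as lossless condensers~\cite{TUZ}.

\section{Computing a Highly Accurate Discrete Optimal Transport}\label{sec:dual}

We first reduce the problem to a single phase, then describe the phase, and finally prove it correct assuming three properties that Section~\ref{sec:monitor} provides. From now on $n$ is an upper bound on $|V|$ that exceeds a suitable constant, and $\ell=\lceil\log_2n\rceil$. An \emph{operation} is a DWNN operation or a RAM instruction.

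For dual weights $y:V\to\R$, the \emph{slack} of a pair $e=(a,b)\in A\times B$ is
\[s_e=c(a,b)+y(a)-y(b).\]
We call $y$ \emph{feasible} if all slacks are nonnegative. Set $\eta(a)=-\mu(a)$, $\eta(b)=\nu(b)$, $D(y)=\langle\eta,y\rangle$ and $\gap(y)=\OPT-D(y)$. Every plan satisfies $c(\tau)-D(y)=\sum_e\tau(e)s_e$. For $H\subseteq A\times B$, let $\OPT(H)$ be the minimum cost of a plan supported on $H$.

\subsection{The Scaling Framework.}
Appendix~\ref{app:scaling} derives Theorem~\ref{thm:main} from the following proposition by scaling the costs and masses.

\begin{proposition}\label{prop:core}
Suppose the costs lie in $[0,1]$ and the masses are positive integers with total $U\le n^4$. With $n^{1+o(1)}$ operations in expectation, one can compute an integral plan $\tau$ and a feasible $y$ with $c(\tau)\le D(y)+1/8$.
\end{proposition}

We keep these assumptions through Section~\ref{sec:monitor}. The algorithm is a sequence of \emph{phases}, with the following guarantee for a parameter $q=n^{o(1)}$.

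\begin{lemma}\label{lem:phase}
Let $\Gamma\in[1/32,U]$, and let $y^{\rm in}$ be feasible with $\gap(y^{\rm in})\le2\Gamma$. With probability at least $1-1/n$, a phase uses $n^{1+o(1)}$ operations and returns a feasible $y$ with one of two outcomes:
\begin{itemize}
\item \emph{progress:} $D(y)\ge D(y^{\rm in})+\Gamma/(40q)$;
\item \emph{stall:} it also returns a set $H$ of pairs with $\OPT(H)\le D(y)+\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Start with $y=0$ and $\Gamma=U$, and run phases. After a stall we have $\gap(y)\le\Gamma$; we then stop if $\Gamma\le1/16$ and halve $\Gamma$ otherwise. Each value of $\Gamma$ sees at most $80q+1$ phases, so there are $n^{o(1)}$ phases in total.

Finally, round the costs on $H$ down to multiples of $1/(16U)$. Minimum-cost flow with $m$ arcs and polynomially bounded integer data can be solved exactly in $m^{1+o(1)}$ time~\cite{BCK23}. Applying this to $H$ gives an integral plan of cost at most $\OPT(H)+1/16\le D(y)+1/8$. We verify this inequality, and we verify feasibility with $O(n)$ DWNN operations (a successful phase leaves all slacks strictly positive). We restart if a check fails, if a phase meets a nonpositive slack, or if the operation budget is exceeded.
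\end{proof}

\subsection{Algorithm for One Phase.}
We use the following data structure as a black box. For an undirected multigraph with capacities $u_e>0$ and a vector $z$ on its vertices, write $\|z\|=\sum_{e=vv'}u_e|z(v)-z(v')|$.

\begin{fact}[{\cite[Definition 5.2 and the theorems following it]{BCK24}}]\label{fact:cut}
There is a deterministic data structure for a connected capacitated multigraph, a vector $g$ on its vertices with sum zero, and a threshold $\gamma\in(0,1)$. It stores a vector $y$ implicitly. It supports reading an entry of $y$; inserting, deleting or reweighting an edge; and adding a multiple of $\one_v-\one_{v'}$ to $g$. It maintains numbers $\hat g,\hat u$ and an implicit vertex set $S$ with
\[\hat g=\langle g,\one_S\rangle,\qquad \hat u\ge\|\one_S\|,\qquad \frac{\hat g}{\hat u}\le\frac1\alpha\min_{\|z\|>0}\frac{\langle g,z\rangle}{\|z\|}.\]
A \emph{toggle} adds $t\one_S$ to $y$, for a given $0<t\le1/\hat u$. It reports a set of edges that includes every $e=vv'$ for which $u_e(y(v)-y(v'))$ has changed by at least $\gamma$ since $e$ was inserted or last reported.

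Suppose the graph size and the number of calls are at most $m$, and all $u_e$, $1/u_e$ and $|g(v)|$ are $m^{O(1)}$. Then $\alpha=m^{o(1)}$, each initial edge and each call costs amortized time $m^{o(1)}/\gamma$, and $T$ toggles report at most $m^{o(1)}T/\gamma$ edges.
\end{fact}

Fix $\alpha=n^{o(1)}$, $\alpha\ge1$, valid for all $m\le n^3$. Section~\ref{sec:monitor} chooses a tolerance $\delta$, with $1/\delta=n^{o(1)}$ an integer, and a budget $P=n^{1+o(1)}$. Set
\[\gamma=\frac1{20\alpha},\quad q=\frac{4\ell}\delta,\quad E=8q\ell P,\quad T=\Big\lceil\frac E{\gamma^2}\Big\rceil,\quad \beta=\frac{20qE}\Gamma,\quad \rho=\frac\Gamma{40qU}.\]
The phase starts at $y^0=y^{\rm in}+\rho\one_A$. All initial slacks $s^0_e$ are then at least $\rho\ge n^{-5}$, and $D(y^0)=D(y^{\rm in})-\Gamma/(40q)$.

\subsubsection*{The graph.}
The vertices given to Fact~\ref{fact:cut} are $V$ and $P$ auxiliary vertices called \emph{hubs}, on which $\eta$ and $y^0$ vanish. There are three kinds of edges.
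\begin{itemize}
\item A fixed spanning star with capacities $n^{-10}$ keeps the graph connected.
\item A \emph{pin} is a copy of a pair $e\in A\times B$. A pair may be pinned many times, and pins are never removed. A pin stores a \emph{recorded slack} $\bar s_e$ and an \emph{anchor} $\lambda_e\ge\bar s_e$, both equal to the current slack when it is created. Set $\psi_e=(\lambda_e/\bar s_e)^q\ge1$. The capacity of the pin is $u_e=q\psi_e/\bar s_e$.
\item A \emph{probe} joins a point of $V$ to a hub. Probes serve only to detect movement.
\end{itemize}
We maintain $g=-\beta\eta-\sum_{\text{pins }e=(a,b)}u_e(\one_a-\one_b)$.

\subsubsection*{The main loop.}
First pin the at most $n$ pairs in the support of a greedily constructed plan, and start the \emph{monitor} of Section~\ref{sec:monitor}. Then repeat the following.
\begin{itemize}
\item[(i)] If $\sum_{\rm pins}\psi_e\ge4E$, or if $T$ steps have been made, return $y$ and declare progress.
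\item[(ii)] If $\hat g/\hat u>-1/(2\alpha)$, return $y$ and the set $H$ of pinned pairs, and declare a stall.
\item[(iii)] Make a \emph{step}: toggle with $t=\gamma/\hat u$.
\item[(iv)] For each reported pin, set $\bar s_e\leftarrow s_e$ and $\lambda_e\leftarrow\max\{\lambda_e,s_e\}$, and update $u_e$ and $g$. Pass the reported probes to the monitor, which may create pins and create or delete probes.
\end{itemize}
The monitor will ensure three properties.
\begin{description}
\item[(M1)] At most $P$ pins are created.
\item[(M2)] Whenever (ii) is reached, every $z:V\to\R$ extends to the hubs, with values in $z(V)$, so that the probes contribute no more to $\|z\|$ than the pins do.
\item[(M3)] After every step, every pair in $A\times B$ has slack at least $\rho/2$.
\end{description}

\subsection{Proof of Correctness.}
Each step adds to $y$ a vector $z$ with
\begin{equation}\label{eq:step}
\|z\|\le\gamma\qquad\text{and}\qquad\langle g,z\rangle\le-\gamma/(2\alpha)=-10\gamma^2.
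\end{equation}
Before a step, every pin has $u_e|s_e-\bar s_e|<\gamma$. Since $u_e\ge q/\bar s_e$, at all times, including along the segment traversed by a step, we have
\begin{equation}\label{eq:stable}
|s_e/\bar s_e-1|\le2\gamma/q.
\end{equation}

\begin{lemma}\label{lem:pin}
If a pinned pair has slack $s$ at some moment, its slack is at least $(1-\delta)s$ for the rest of the phase.
\end{lemma}
\begin{proof}
Consider a later step, and let $\lambda_e$ be the anchor at its start. Anchors never decrease, so $s\le(1+2\gamma/q)\lambda_e$ by~\eqref{eq:stable}. Test (i) gives $\psi_e<4E$, so the slack after the step is at least $(1-2\gamma/q)(4E)^{-1/q}\lambda_e$. As $E\le n^3$, the ratio of the two slacks is at least $1-(4\gamma+\ln4E)/q\ge1-\delta$.
\end{proof}

\begin{lemma}\label{lem:progress}
Suppose (M1) holds, and (M3) holds for the first $t$ steps. Then all slacks are at most $8U$ up to and including step $t$. If the phase declares progress after $t$ steps, then $D(y)\ge D(y^0)+\Gamma/(20q)$.
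\end{lemma}
\begin{proof}
First suppose that $y$ is feasible and $\gap(y)\le3U$. Every pair used by an integral optimal plan has slack at most $3U$. Given $(a,b)$, choose such pairs $(a,b')$ and $(a',b)$. Then
\begin{equation}\label{eq:upper}
s_{(a,b)}\le s_{(a,b')}+s_{(a',b)}-s_{(a',b')}+2\le8U.
\end{equation}
This applies to $y^0$. Now consider the potential
\[\Psi=\sum_{\rm pins}(\lambda_e/s_e)^q-\beta\big(D(y)-D(y^0)\big),\]
which is zero before the first pin is created. The derivative of the term of $e$ with respect to $s_e$ is $-u_e(\bar s_e/s_e)^{q+1}$. By~\eqref{eq:stable}, this is within $5\gamma u_e$ of $-u_e$. Hence a step $z$ changes $\Psi$ by at most $\langle g,z\rangle+5\gamma\|z\|\le-5\gamma^2$.

Creating a pin adds $1$ to $\Psi$. Raising an anchor from $\lambda$ to $\lambda'$ adds $1-(\lambda/\lambda')^q\le q\ln(\lambda'/\lambda)$. While the anchors lie in $[\rho/2,8U]$, each pin therefore adds at most $1+q\ln(16n^9)\le8q\ell$ in total, and after $t$ steps
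\begin{equation}\label{eq:pot}
\beta\big(D(y)-D(y^0)\big)\ \ge\ \sum_{\rm pins}(\lambda_e/s_e)^q+5\gamma^2t-E.
\end{equation}
In particular $D(y)\ge D(y^0)-\Gamma/(20q)$ immediately after the step, so $\gap(y)\le3\Gamma\le3U$. By (M3) and~\eqref{eq:upper}, the new anchors again lie in $[\rho/2,8U]$. The first claim follows by induction.

When progress is declared, either $t=T$, or the sum in~\eqref{eq:pot} is at least $\frac12\sum\psi_e\ge2E$. In both cases $D(y)-D(y^0)\ge E/\beta=\Gamma/(20q)$.
\end{proof}

\begin{lemma}\label{lem:stall}
If (M1)--(M3) hold and the phase stalls, then $\OPT(H)\le D(y)+\Gamma$.
\end{lemma}
\begin{proof}
The set $H$ supports a plan. Shortest-path distances in the residual graph of an optimal plan on $H$ give weights $y^*$ with entries in $[-n,n]$, nonnegative slacks on $H$, and $D(y^*)=\OPT(H)$. Suppose $D(y^*)>D(y)+\Gamma$. Let $z=y^*-y$ on $V$, extended as in (M2), and let $W$ be the contribution of the pins to $\|z\|$.

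For a pin $e=(a,b)$ we have $z(a)-z(b)\ge-s_e\ge-2\bar s_e$. Thus $-(z(a)-z(b))\le4\bar s_e-|z(a)-z(b)|$. Since test (i) did not stop the phase,
\[\langle g,z\rangle\le-\beta\Gamma+4q\sum_{\rm pins}\psi_e-W\le-4qE-W.\]
By Lemma~\ref{lem:progress}, the entries of $z$ differ by $O(n^4)$, so the star contributes at most $1$ to $\|z\|$. Hence $\|z\|\le2W+1$ and $\langle g,z\rangle/\|z\|\le-1/2$. Fact~\ref{fact:cut} gives $\hat g/\hat u\le-1/(2\alpha)$, contradicting the stall.
\end{proof}

\section{Keeping All Slacks Positive}\label{sec:monitor}

In this section, we describe the monitor, prove (M2) and (M3), and then bound its cost and prove (M1). Set
\[Q=2^{\lceil\sqrt\ell\,\rceil},\quad k=\lceil3\sqrt\ell\,\rceil,\quad h=5\ell^2,\quad J_i=9(4\ell+2)^i,\quad K=100\ell J_k,\quad \delta=\frac1{4hK}.\]
Then $Q^k\ge n^3$ and $2^k=Q^{O(1)}$. Both $Q$ and $K$ are $n^{o(1)}$, and $Q$ grows faster than every fixed power of $\ell$. We also use the number $\kappa=Q^{O(1)}$ from Lemma~\ref{lem:skeleton} and an integer $\Lambda\ge4h\kappa K$ fixed in Section~\ref{sec:eff}.

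\subsection{Algorithm.}
We run a separate copy of the following algorithm for each of the $O(\ell)$ powers of two $\sigma\in[\rho,16U]$. Let $\xi=\sigma/K$, and let $G$ be the bipartite graph of pairs with $s^0_e\le\sigma$. This graph is fixed during the phase and is never constructed. If a set is stored in a DWNN structure with weights $y^0$ on $B$, or $-y^0$ on $A$, one query finds a $G$-neighbor of a given point in that set. A pair is \emph{live} if its slack has not yet exceeded $\sigma$ in this phase. Live pairs are edges of $G$.

\subsubsection*{Clusters.}
We maintain possibly overlapping subsets of $V$ called \emph{clusters}, starting with the single cluster $V$. A \emph{split} of a cluster $C$ is a pair of disjoint sets $S,X\subseteq C$ such that
\[0<|S|\le|C|/2,\qquad |X|\le|S|/\ell,\qquad\text{no live pair joins $S$ to }C\setminus(S\cup X).\]
To perform it, we remove the points of $S$ from $C$ and create a new cluster $S\cup X$, a \emph{child} of $C$. A cluster with at most $Q^2$ points is \emph{dissolved}: we pin all edges of $G[C]$ and discard $C$. Thus every live pair lies in a cluster or is pinned.

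A child has at most $3/4$ of the size of its parent, so there are at most $3\ell$ generations. The sets $S$ removed from one cluster are disjoint, so the total initial size grows by a factor of at most $1+1/\ell$ per generation. Consequently,
\begin{equation}\label{eq:size}
\text{the initial sizes of all clusters ever created sum to }O(n\ell).
\end{equation}
All our splits come from the following observation.

\begin{lemma}\label{lem:grow}
If $\emptyset\ne Y_0\subseteq\dots\subseteq Y_h\subsetneq Y\subseteq V$, then for some $i<h$,
\[|Y_{i+1}\setminus Y_i|\le\min\{|Y_i|,|Y\setminus Y_{i+1}|\}/(2\ell).\]
\end{lemma}
\begin{proof}
Otherwise the ratio $|Y_i|/|Y\setminus Y_i|$ grows by a factor of at least $1+1/(2\ell)$ at each index, and so by at least $2^{h/(2\ell)}>n^2$ in total. But it lies in $[1/n,n]$.
\end{proof}

\subsubsection*{Labels.}
Each cluster $C$ receives an unused hub $o_C$. While $v\in C$, a probe of capacity $u_\sigma=\Lambda/(4h\kappa\sigma)$ joins $v$ to $o_C$. The \emph{position} of $v$ in $C$ is
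\[\chi(v)=\big(y(v)-y^0(v)-y(o_C)\big)/\xi.\]
The cluster keeps an integer \emph{label} $x(v)$, initially the integer nearest to $\chi(v)$. When the probe of $v$ is reported and $|\chi(v)-x(v)|\ge1$, we change $x(v)$ by one towards $\chi(v)$. We call this a \emph{move}.

Since $u_\sigma\xi\ge1$, a position changes by at most $2\gamma\le1/4$ between reports. Therefore $|\chi(v)-x(v)|\le5/4$ at all times, and each move is preceded by a change of at least $1/2$ in $\chi(v)$ since the label was last set. For a pair $e=(a,b)$ inside $C$ we always have
\begin{equation}\label{eq:track}
\big|s_e-s_e^0-\xi\,(x(a)-x(b))\big|\le4\xi.
\end{equation}
By~\eqref{eq:step}, a single step changes the slack of such a pair by at most $\gamma/u_\sigma\le\xi$.

\subsubsection*{Keeping clusters narrow.}
A cluster is \emph{narrow} if its labels differ by at most $2hK$. If $C$ is not narrow, apply Lemma~\ref{lem:grow} with $Y=C$ and $Y_i=\{v:x(v)\le\min x+2iK\}$. Let $X=Y_{i+1}\setminus Y_i$, and let $S$ be the smaller of $Y_i$ and $C\setminus Y_{i+1}$. As long as slacks are positive, \eqref{eq:track} shows that the labels of a live pair differ by at most $K+4\le2K$. So $(S,X)$ is a split, and we perform it. With the labels kept in a search tree, it is found in $\tO(|S|)$ time.

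\subsubsection*{Holding clusters together.}
A \emph{skeleton} of $C$ is a collection of paths in $G[C]$ such that for every $z:C\to\R$ there is a $\zeta\in z(C)$ with
\begin{equation}\label{eq:skeleton}
\sum_{v\in C}|z(v)-\zeta|\le\kappa\sum_{\text{paths }\pi}\ \sum_{(a,b)\in\pi}|z(a)-z(b)|.
\end{equation}
We prove the next lemma in Appendix~\ref{app:skeleton}.

\begin{lemma}\label{lem:skeleton}
There are a number $\kappa=Q^{O(1)}$ and a procedure with the following guarantee. Let $C$ be a cluster of initial size $N_0$ that undergoes adaptively chosen splits. Whenever the procedure is called, it may perform further splits, after which $C$ is dissolved or has a skeleton. Over the lifetime of $C$, the number of operations and the total length of the paths created are $N_0Q^{O(1)}$, plus $O(1)$ operations per call. The failure probability is at most $n^{-5}$.
\end{lemma}

Whenever a path is created, each of its edges receives $\Lambda$ new pins. At the start of the phase and after each step, the monitor first makes all required moves. It then processes the new and affected clusters until every cluster is narrow and has a skeleton.

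\subsubsection*{Pinning random pairs.}
An \emph{event} of a cluster is a move or the removal of one point. Events are processed one at a time. Let $C_t$ and $x_t$ be the cluster and its labels after $t$ events. For $t'\le t$ and an edge $e=(a,b)$ of $G[C_t]$, define
\[\loss_e(t',t)=\big(x_{t'}(a)-x_{t'}(b)\big)-\big(x_t(a)-x_t(b)\big).\]
For $\theta\ge0$, let $F(t',t,\theta)$ be the set of edges of $G[C_t]$ with $\loss_e(t',t)>\theta$. This set may be very large, but Appendix~\ref{app:sample} shows how to sample from it.

\begin{lemma}\label{lem:sample}
There is a structure that uses $Q^{O(1)}$ operations per initial point of a cluster, and whose initialization fails with probability at most $n^{-5}$, with the following property. At any time $t$, given $m\ge\max\{1,t-t'\}$ and $\theta\ge0$, it uses $mQ^{O(1)}$ operations and returns a random subset of $F=F(t',t,\theta)$. For any family of at most $(3n+1)^m$ subsets of $F$ determined before the call, with probability at least $1-n^{-5}$ the sample meets every member of size greater than $|F|/(2Q)$.
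\end{lemma}

Immediately after event $t$, we do the following for each $i\in\{1,\dots,k\}$ such that $Q^{i-1}$ divides $t$. For each nonnegative multiple $t'$ of $Q^{i-1}$ in $[t-Q^i,t)$ and each $j\in\{0,\dots,2\ell-1\}$, we sample from $F(t',t,2jJ_{i-1})$ with $m=Q^i$, and we pin every sampled pair once. This completes the description of the monitor.

\subsection{Proof of Correctness.}
Section~\ref{sec:eff} shows, by a count that does not use the lemmas below, that (M1) holds and that a phase has at most $n^2$ clusters, events and sampling calls. We argue by induction on the steps, so we may assume that (M3) has held so far.

In a narrow cluster, \eqref{eq:track} bounds the slack of each edge of $G[C]$ by $\sigma+2h\sigma+4\xi$. A step adds at most $\xi$, and children are subsets of their parents. Hence at all times
\begin{equation}\label{eq:narrow}
s_e\le4h\sigma\qquad\text{for every cluster $C$ and every edge $e$ of }G[C].
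\end{equation}

\begin{lemma}\label{lem:M2}
Property (M2) holds.
\end{lemma}
\begin{proof}
By~\eqref{eq:stable} and~\eqref{eq:narrow}, each pin on a current skeleton path has capacity at least $q/\bar s_e\ge1/(4h\sigma)$. The $\Lambda$ pins belonging to one edge of one path thus have total capacity at least $\kappa u_\sigma$. Give $o_C$ the value $\zeta$ from~\eqref{eq:skeleton}, multiply that inequality by $u_\sigma$, and sum over all clusters and scales. No pin is used twice. Hubs without probes receive any value in $z(V)$.
\end{proof}

The next lemma is the main step. It extends near-monotonicity from the pinned pairs to all edges of a cluster.

\begin{lemma}\label{lem:loss}
With probability $1-O(n^{-3})$, the following holds for every cluster. For $0\le i\le k$, all $t'\le t\le t'+Q^i$, and every edge $e$ of $G[C_t]$, we have $\loss_e(t',t)\le J_i$.
\end{lemma}
\begin{proof}
Consider a sampling call at time $t$, with set $F$ and parameter $m$. Call $e\in F$ \emph{bad} for this call if, at some time $t^*\in(t,t+m]$, it is still an edge of $G[C_{t^*}]$ and $\loss_e(t,t^*)>9$.

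A sampled edge is never bad. Indeed, by Lemma~\ref{lem:pin} and~\eqref{eq:narrow} its slack drops by at most $4h\sigma\delta=\xi$, so by~\eqref{eq:track} its loss is at most $9$. On the other hand, the set of bad edges is determined by the next at most $m$ events. Each event has at most $3n$ possibilities, so this set belongs to a family of at most $(3n+1)^m$ sets that is determined before the call. By Lemma~\ref{lem:sample} and a union bound over the calls, we may assume that
\begin{equation}\label{eq:bad}
\text{in every call, at most $|F|/(2Q)$ edges are bad.}
\end{equation}

We now use induction on $i$. One event causes a loss of at most $1\le J_0$. Let $i\ge1$ and $J=J_{i-1}$, and call the multiples of $Q^{i-1}$ \emph{checkpoints}. If $[t',t]$ contains no checkpoint, the induction hypothesis applies. Otherwise, let $t_0<\dots<t_r$ be the checkpoints in it, where $r\le Q$. Define
\[F_{j,p}=F(t_0,t_p,2jJ),\qquad F_j=\bigcup_{p=1}^rF_{j,p}.\]
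Let $j<2\ell$ and $e\in F_{j+1}$, and let $p$ be the first index with $e\in F_{j,p}$. Then $\loss_e(t_0,t_{p-1})\le2jJ$, so $\loss_e(t_0,t_p)\le(2j+1)J$ by the induction hypothesis. At some later checkpoint the loss since $t_0$ exceeds $(2j+2)J$. As $J\ge9$, the edge $e$ is bad for the call that sampled from $F_{j,p}$. By~\eqref{eq:bad},
\[|F_{j+1}|\le\sum_{p=1}^r\frac{|F_{j,p}|}{2Q}\le\frac{|F_j|}2.\]
Since $|F_0|<n^2$, the set $F_{2\ell}$ is empty. Thus $\loss_e(t_0,t_r)\le4\ell J$ for every edge $e$ of $G[C_t]$. The intervals $[t',t_0]$ and $[t_r,t]$ contribute at most $J$ each, for a total of $(4\ell+2)J=J_i$.
\end{proof}

\begin{lemma}\label{lem:M3}
No slack ever falls below half of its largest earlier value. In particular, (M3) holds.
\end{lemma}
\begin{proof}
Consider a pair $e$ just before a step, and let $s^*$ be its largest slack so far. By Lemma~\ref{lem:progress} we have $\rho\le s^*\le8U$, so some scale satisfies $s^*\le\sigma<2s^*$. At this scale $e$ has always been live. It has therefore passed through a chain of at most $3\ell$ clusters, each a child of the previous one, and it is pinned if the last one has been dissolved.

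A cluster has at most $Q^k$ events. By Lemma~\ref{lem:loss} and~\eqref{eq:track}, the slack of $e$ drops by at most $(J_k+8)\xi\le2J_k\xi$ over any period spent in one cluster. After a dissolution it drops by at most $\delta\sigma\le\xi$. The coming step lowers it by at most $\xi$. Its slack after the step is thus at least
\[s^*-(6\ell J_k+2)\xi\ \ge\ s^*-\sigma/4\ \ge\ s^*/2.\qedhere\]
\end{proof}

\subsection{Efficiency analysis.}\label{sec:eff}
Let $M$ be the total number of moves, over all clusters and scales. Each move accounts for at least $u_\sigma\xi/2=\Lambda/(8h\kappa K)$ of the sum of the norms of the steps. That sum is at most $\gamma T\le16q\ell P/\gamma$. Hence
\[M\le\frac{128h\kappa Kq\ell}\gamma\cdot\frac P\Lambda.\]
By~\eqref{eq:size}, there are $M+O(n\ell^2)$ events. For each $i$, a cluster makes at most $2\ell Q$ sampling calls once every $Q^{i-1}$ events, and each costs $Q^{i+O(1)}$. Sampling therefore uses $(M+n)Q^{O(1)}$ operations and pins. By~\eqref{eq:size} and Lemma~\ref{lem:skeleton}, the initial plan, the splits, the skeletons and the dissolutions use $\Lambda nQ^{O(1)}$ operations and pins.

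It follows that there is an integer $Z=n^{o(1)}$, with $Z\ge4h\kappa K$, that depends on neither $\Lambda$ nor $P$ and satisfies
\[M\le ZP/\Lambda,\qquad \#\text{pins}\le Z\Lambda n+ZM.\]
We set $\Lambda=2Z^2$ and $P=2Z\Lambda n$. Then there are at most $P/2+P/2$ pins, which is (M1), and there are enough hubs.

The quantities $P$, $T$ and $M$, the number of reported edges, and the work of the monitor are all $n^{1+o(1)}$. Slacks lie in $[\rho/2,8U]$, and $1\le\psi_e\le8E$ by test (i) and~\eqref{eq:stable}, so the numbers given to Fact~\ref{fact:cut} are polynomially bounded. That structure thus takes $n^{1+o(1)}$ time. The total failure probability is $O(n^{-3})$. Lemmas~\ref{lem:progress}, \ref{lem:stall}, \ref{lem:M2} and~\ref{lem:M3} now give Lemma~\ref{lem:phase}, and with it Theorem~\ref{thm:main}.

\section{Applications to Geometric Transport and Matching}

We use three known data structures. Dynamic additively weighted Euclidean nearest neighbors in the plane take polylogarithmic amortized expected time per operation~\cite{KMRSS}, and so do dynamic extreme-point queries in $\R^3$~\cite{Chan}. With fixed tie-breaking, their answers do not depend on their random choices, so adaptive use is harmless.

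For $d'\ge4$ and $n\le m\le n^{\lfloor d'/2\rfloor}$, a point set in $\R^{d'}$ can be maintained with $O^*(m/n)$ amortized update time so that a point in a query halfspace, if there is one, is found in $O^*(n/m^{1/\lfloor d'/2\rfloor})$ time~\cite{AM}. Balancing the two bounds gives $O^*(n^{1-2/(\lfloor d'/2\rfloor+1)})$ time per operation.

Any of these queries can be restricted to points whose weight is at least a given value. For this we keep one structure at each node of a weight-balanced search tree on the weights, which costs a factor $O(\log^2n)$.

\begin{proof}[Proof of Theorem~\ref{thm:geo}]
The condition $|u-v|^2-w(u)\le\theta$ says that the point $(u,|u|^2-w(u))\in\R^{d+1}$ lies in a halfspace determined by $v$ and $\theta$. The condition $|u-v|-w(u)\le\theta$ says that $w(u)\ge-\theta$ and that $(u,w(u),|u|^2-w(u)^2)\in\R^{d+2}$ lies in such a halfspace. We use the structures above on these lifted points, except for the planar Euclidean cost, where we use~\cite{KMRSS} directly.
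\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:match}]
Make the two sides equal in size by adding isolated vertices, and give every vertex unit mass. Let edges have cost $0$ and non-edges cost $1$. The zero-cost pairs of an optimal integral plan form a maximum matching. A DWNN query asks for a neighbor of weight at least $-\theta$, or for any vertex of weight at least $1-\theta$, so it takes $\tO(\Phi(n))$ time. Now apply Theorem~\ref{thm:main} with $\eps=1/2$.

For (a), an intersecting disk is found by a Euclidean nearest-neighbor query with the radii as weights. For (b), perform a binary search on the squared length of the longest edge, which is an integer at most $2R^2$, and use (a) for each test.
\end{proof}

\appendix
\section{Missing Details of Section~\ref{sec:dual}}\label{app:scaling}

We derive Theorem~\ref{thm:main} from Proposition~\ref{prop:core}. Points of zero mass are dropped from every instance.

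\subsubsection*{Scaling the costs.}
Suppose the masses are integers with total $U\le n^4$, and the costs lie in $[0,\Delta]$. We maintain a feasible $y$ with $\gap(y)\le\Gamma$, starting from $y=0$ and $\Gamma=U\Delta$. Let $c'(e)=\min\{s_e/(4\Gamma),1\}$. A DWNN structure for $c'$ consists of one for $c$ and a heap of the weights. The optimal cost under $c'$ is at most $1/4$.

Proposition~\ref{prop:core} returns an integral plan $\tau$ and weights $y'$, feasible for $c'$, with $c'(\tau)\le D(y')+1/8<1$. So $\tau$ uses no pair with $c'(e)=1$. The weights $y+4\Gamma y'$ are feasible for $c$, and
\[c(\tau)-D(y+4\Gamma y')=4\Gamma\big(c'(\tau)-D(y')\big)\le\Gamma/2.\]
We continue with these weights and with $\Gamma/2$. After $O(\log(2U\Delta/\eps))$ rounds, $\tau$ is $\eps$-close.

\subsubsection*{Scaling the masses.}
For arbitrary integer masses, define instance $j$ by rounding all prefix sums of $\mu$ and of $\nu$ down to multiples of $2^j$. The two totals agree. Instance $0$ is the input, and instance $j_0=\lceil\log_2(U+1)\rceil$ has no mass. Each mass changes by at most $2^j$ between instances $j+1$ and $j$.

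Let $\tau$ be an $\eps'$-close plan for instance $j+1$ whose entries are multiples of $2^{j+1}$, and let $\tau^*$ be optimal for instance $j$. Decompose the flow $\tau^*-\tau$, without cancellation, into a circulation $f$ and simple paths of total value at most $n2^j$. Then $\tau+f$ is a plan for instance $j+1$, so $c(f)\ge-\eps'$. Hence $\tau^*-f$ is an $\eps'$-close plan for instance $j$, and it is entrywise at least $\max\{\tau-n2^j,0\}$.

We may therefore commit to the mass $\max\{\tau-n2^j,0\}$. The remaining masses are nonnegative multiples of $2^j$ with total at most $n^42^j$. We solve the remaining instance by cost scaling, in units of $2^j$, with additional error $\eps/j_0$. After $j_0$ rounds we have an integral $\eps$-close plan. Each round makes $O(\log(nU\Delta/\eps))$ calls to Proposition~\ref{prop:core} and adds $n^{1+o(1)}$ pairs to the support. This gives the first bound of Theorem~\ref{thm:main}.

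\subsubsection*{Probability distributions.}
Round the prefix sums down to multiples of $1/U$, where $U=\lceil4n\Delta/\eps\rceil$. The masses change by at most $n/U$ in total. A plan for either instance becomes a plan for the other if we discard the excess mass and transport what is missing greedily. This raises the cost by at most $n\Delta/U\le\eps/4$. An $(\eps/2)$-close plan for the rounded instance thus yields an $\eps$-close plan for the input, which gives the second bound.

\section{Missing Details and Proofs of Section~\ref{sec:monitor}}

\subsection{Routing Inside a Cluster.}
We keep the two sides of each cluster $C$ in DWNN structures.

\begin{lemma}\label{lem:route}
Let $R\subseteq C$ with $0<|R|\le|C|/2$, and let $f_0>0$. With $\tO(|R|)$ operations one can find either
\begin{enumerate}
\item[(a)] paths in $G[C]$, each with at most $h$ edges, from all but at most $f_0$ points of $R$ to distinct points of $C\setminus R$, such that each point lies on $\tO(1)$ paths; or
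\item[(b)] a split $(S,X)$ with $|S|\ge f_0/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a point of $C\setminus R$ \emph{free} if no path ends there yet. There are always at least as many free points as unrouted points of $R$, and at most $2|R|$ points are not free.

We work in rounds as long as more than $f_0$ points are unrouted. Consider a round that starts with $f$ unrouted points. A point is \emph{blocked} once it lies on $4\ell(h+1)$ paths of this round. We repeatedly route an unrouted point along a path with at most $h$ edges that avoids blocked points and ends at its first free point. The round succeeds when at least $f/2$ points have been routed. There are at most $\ell+1$ rounds, so if all succeed we obtain (a).

Suppose a round runs out of paths earlier. The set $X_0$ of blocked points has size less than $f/(8\ell)$ and contains no free point. Let $Y=C\setminus X_0$, and let $Y_i$ be the set of points within distance $i$ in $G[Y]$ of an unrouted point of $Y$. Then $|Y_0|\ge f/4$, and $Y\setminus Y_h$ contains all free points, of which there are more than $f/2$. Take $i$ from Lemma~\ref{lem:grow}. Let $S$ be the smaller of $Y_i$ and $Y\setminus Y_{i+1}$, and let $X=X_0\cup(Y_{i+1}\setminus Y_i)$. Then $|S|\ge f/4$ and $|X|\le|S|/\ell$, and no edge of $G$ joins $S$ to $C\setminus(S\cup X)$. This is (b).

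To find the paths, we give each unblocked point a \emph{level} in $\{0,\dots,h+1\}$. Free points have level $0$. The others have level $1$ at the start of the round, or when they cease to be free. Each level is kept in DWNN structures. For level $0$ we use those of $C$, with the non-free points temporarily deleted.

We search depth-first from an unblocked, unrouted point of level at most $h$. At a point of level $j\ge1$, we query for a neighbor of level $j-1$. If there is one we advance; otherwise we raise the level of the point and retreat. Levels of adjacent unblocked points differ by at most one, so a point of level $h+1$ has no admissible path. Every advance is charged to a later raise or to an edge of a completed path. A round thus takes $\tO(h|R|)$ operations.

The sets $Y_i$ contain only non-free points. They are found by a breadth-first search that deletes each point from a DWNN structure when it is reached. Finally, if $S=Y\setminus Y_{i+1}$ then $|C|=O(|R|)$, so $S$ can be listed within the bound.
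\end{proof}

\subsection{Maintaining a Skeleton.}\label{app:skeleton}
A multigraph has \emph{edge expansion} at least $\phi$ if every set $S$ of at most half its vertices is left by at least $\phi|S|$ edges. \emph{Conductance} is defined in the same way, with volume (the sum of degrees) in place of size. We use two known results.

\begin{fact}[Cut-matching game~\cite{KRV}]\label{fact:krv}
On a set of even size $N$, a randomized player proposes $O(\log^2N)$ bisections one after another, spending $\tO(N)$ time. If each is answered by an arbitrary perfect matching across it, the union of the matchings has edge expansion at least $1/2$ with probability at least $1/2$.
\end{fact}

\begin{fact}[Expander pruning~\cite{SW}]\label{fact:prune}
Let a multigraph with $m$ edges and conductance at least $\phi$ undergo at most $\phi m/10$ online edge deletions. A deterministic algorithm maintains a growing set of pruned vertices. After $i$ deletions, this set has volume at most $8i/\phi$, and the time spent is $O(i\phi^{-2}\log m)$. The unpruned vertices, with loops added to preserve their degrees, induce a graph of conductance at least $\phi/6$.
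\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:skeleton}]
We divide the lifetime of $C$ into \emph{eras}. In each era we embed an expander on most of $C$ and attach the other points to it in layers. Let $N>Q^2$ be the size of $C$ at the start of an era.

\medskip\noindent\emph{The core.}
Play the game of Fact~\ref{fact:krv} independently $10\ell$ times on $C$, leaving out one point if $N$ is odd. There are $r=O(\ell^3)$ bisections in all. To answer one, apply Lemma~\ref{lem:route} to one of its halves with $f_0=N/Q^2$. If it returns a split, perform the split and start a new era. Otherwise the paths give all but at most $f_0+1$ edges of a perfect matching, which we complete with arbitrary dummy edges.

With probability at least $1-n^{-10}$, the union of the matchings is an $r$-regular multigraph of conductance at least $1/(2r)$. Apply Fact~\ref{fact:prune} to it and delete the dummy edges. Whenever a point leaves $C$, delete all edges whose paths contain it. The era ends as soon as a split brings the number of points removed in it above $N/Q^2$; that split is not passed to the pruning algorithm. Hence only $\tO(N/Q^2)$ edges are deleted, which is within the limit of Fact~\ref{fact:prune}.

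The \emph{core} $L_0$ is the set of unpruned vertices of positive degree. It is contained in $C$, it only shrinks during the era, and it induces a graph of edge expansion at least $1/(12r)$. Also $|C\setminus L_0|=\tO(N/Q^2)\le N/Q$.

\medskip\noindent\emph{The layers.}
We partition $C\setminus L_0$ into layers $L_1,\dots,L_k$ and a set $L_{k+1}$ of \emph{loose} points; initially all these points are loose. For $1\le i\le k$, each point of $L_i$ has a path in $G[C]$ to a \emph{parent} in an earlier layer or in the core. The paths of a layer come from one call to Lemma~\ref{lem:route}, so its points have distinct parents. A point of $C$ is \emph{detached}, and becomes loose, when it leaves the core, when a point of its path leaves $C$, or when its parent is detached.

A point has at most one child in each later layer, and so at most $2^k$ descendants including itself. Each point lies on $\tO(1)$ current paths. The number $I$ of detachments in an era is therefore $\tO(2^kN)$.

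Let $R_i=L_i\cup\dots\cup L_{k+1}$ and $n_i=N/Q^i$. We have $|R_1|\le n_1\le|C|/2$ and $n_{k+1}<1$. While there is a loose point, take the smallest $i\in\{1,\dots,k\}$ with $|R_{i+1}|>n_{i+1}$. Then $|R_i|\le n_i$. Apply Lemma~\ref{lem:route} to $R_i$ with $f_0=n_{i+1}/2$. If it returns a split, perform it. Otherwise \emph{rebuild} layer $i$: the routed points form $L_i$, and all other points of $R_i$ become loose.

\medskip\noindent\emph{The cost.}
A call at index $i$ costs $\tO(n_i)$. If it returns a split, at least $n_i/(8Q)$ points leave $C$, so such calls cost $\tO(QN)$ per era.

Let $b_i$ be the number of rebuilds of layer $i$ in the era. Each leaves $|R_{i+1}|\le n_{i+1}/2$. Before the next one, either an earlier layer is rebuilt or there are at least $n_{i+1}/2$ detachments. Hence
\[b_i\le1+2I/n_{i+1}+\sum_{j<i}b_j,\qquad\text{and so}\qquad b_i\le2^i(1+2I/n_{i+1}).\]
The rebuilds thus cost $\tO(4^kQN)$, and the whole era costs $NQ^{O(1)}$. Every era except the last removes at least $N/(4Q^2)$ points, so the values $N$ of all eras sum to $O(Q^2N_0)$. This gives the bound $N_0Q^{O(1)}$. There are at most $n$ eras, which gives the failure probability.

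\medskip\noindent\emph{The inequality.}
When no point is loose, take as skeleton the paths of the surviving expander edges and the paths of the layers. Given $z$, let $W$ be the double sum in~\eqref{eq:skeleton}, and let $\zeta\in z(L_0)$ be a median of $z$ on the core. Set $\Sigma_i=\sum_{v\in L_0\cup\dots\cup L_i}|z(v)-\zeta|$.

Apply edge expansion in the core to the sets $\{z>\theta\}$ for $\theta>\zeta$ and $\{z<\theta\}$ for $\theta<\zeta$, and integrate over $\theta$. With the triangle inequality along the paths, this gives $\Sigma_0\le12rW$. Since the points of a layer have distinct parents, $\Sigma_i\le2\Sigma_{i-1}+W$. Therefore $\Sigma_k\le13r2^kW$, which is~\eqref{eq:skeleton} with $\kappa=O(\ell^32^k)$.
\end{proof}

\subsection{Sampling the Pairs That Lose Slack.}\label{app:sample}
A DWNN query may return any neighbor it likes. We force it to return a random one by hashing. The hash functions will work for all subsets at once, so it does not matter that the queries depend on them.

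\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $\omega=1/(32Q)$ and $r=30\ell/\omega$. For each $j\in\{0,\dots,2\ell\}$, choose $r$ independent uniformly random functions from the initial cluster to $\{1,\dots,2^j\}$. A \emph{$j$-cell} is one of these functions together with one value, and it contains the points mapped to that value. There are $r2^j$ $j$-cells.

\medskip\noindent\emph{The hash functions.}
We claim that, with probability at least $1-n^{-5}$, the following holds for every $j$ and every set $N$ of at most $\omega2^j$ points:
\begin{equation}\label{eq:hash}
\text{at least $(1-4\omega)r|N|$ of the $j$-cells contain exactly one point of $N$.}
\end{equation}
Fix $j$ and a nonempty $N$, and expose the $r|N|$ hash values in order. Each repeats an earlier value of the same function with conditional probability at most $\omega$. By a Chernoff bound, more than $2\omega r|N|$ repeats occur with probability at most $e^{-\omega r|N|/3}\le n^{-10|N|}$. The number of values that are not alone in their cell is at most twice the number of repeats. A union bound over $j$ and $N$ proves the claim.

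\medskip\noindent\emph{The data structure.}
Between calls, every point has \emph{shift} $0$. For each nonempty cell, each side and each dyadic interval of shifts, we keep the corresponding points of the cluster in a DWNN structure. Shifts are polynomially bounded, so a point lies in $Q^{O(1)}$ structures.

In a call, the event log gives the set $M$ of at most $m$ points of $C_t$ that moved between times $t'$ and $t$. We temporarily give each $v\in M$ the shift $x_t(v)-x_{t'}(v)$. The loss of $(a,b)$ is the shift of $b$ minus the shift of $a$. As $\theta\ge0$, every edge of $F$ has an endpoint in $M$. For $v\in M$, let $N_v$ be its set of neighbors in $F$, so that $\sum_{v\in M}|N_v|\le2|F|$. With $\tO(1)$ operations we can find a point of $N_v$ in a given cell, or learn that there is none.

\medskip\noindent\emph{Estimating degrees.}
For each $v\in M$ and each $j$, test $O(\ell/\omega)$ random $j$-cells. By a Chernoff bound, with probability at least $1-n^{-6}$ this yields sets $M_j\subseteq M$ with the following property. If $N_v$ meets at least an $\omega/4$ fraction of the $j$-cells then $v\in M_j$, and if it meets less than an $\omega/8$ fraction then $v\notin M_j$. Every $v\in M_j$ then has $|N_v|\ge\omega2^j/8$, so
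\begin{equation}\label{eq:Mj}
|M_j|\,2^j\le16|F|/\omega.
\end{equation}
If $N_v\ne\emptyset$, let $j(v)$ be the least $j$ with $|N_v|\le\omega2^j$. Then $|N_v|>\omega2^{j(v)-1}$, and~\eqref{eq:hash} gives $v\in M_{j(v)}$.

\medskip\noindent\emph{The sample.}
A \emph{trial} does the following independently for each $j$ with $M_j\ne\emptyset$. It picks a uniform point $v\in M_j$ and a uniform $j$-cell. If it finds a point of $N_v$ in that cell, it adds the corresponding edge to the sample.

Fix $F'\subseteq F$ with $|F'|>|F|/(2Q)$. Call a point $v\in M$ together with a $j(v)$-cell \emph{good} if the cell contains exactly one point of $N_v$, and that point forms an edge of $F'$ with $v$. Picking a good combination forces the sample to meet $F'$. By~\eqref{eq:hash}, the number of good combinations is at least
\[r|F'|-4\omega r\sum_{v\in M}|N_v|\ \ge\ \frac{r|F|}{4Q}.\]
By~\eqref{eq:Mj}, a trial picks each of them with probability at least $\omega/(16r|F|)$. The success probabilities of its independent picks therefore sum to at least $\omega/(64Q)$, and the trial misses $F'$ with probability at most $\exp(-2^{-11}Q^{-2})$.

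After $O(Q^2m\ell)$ trials, this probability is at most $n^{-6}(3n+1)^{-m}$. A union bound over the given family completes the proof. The call uses $mQ^{O(1)}$ operations, including those that reset the shifts.
\end{proof}

\end{document}
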